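\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}

\title{The distance profile and the radius of random maps of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
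\maketitle

\begin{abstract}
We count bipartite quadrangulations of every genus according to the number of
vertices at each distance from the root. The generating series is the product of
two expectations in a tridiagonal matrix model. For weights that are affine in
the distance, the two factors come from the Dumitriu--Edelman model at $\beta$
and at $-\beta$. A continuous form of this identity gives the exact law of the
radius of the Brownian surface of any genus $g\geq1$, in terms of elliptic
integrals. This extends to all genera a computation of Delmas for the sphere.
\end{abstract}

\section{Introduction}

Two methods dominate the enumeration of maps. Matrix integrals \cite{BIPZ} treat
all genera at once, but do not record graph distances. Bijections with labelled
trees and one-face maps \cite{CS,CMS} record the distances to a vertex, but
become harder to use as the genus grows. Exact distance statistics are therefore
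known mainly on the sphere. There, Bouttier, Di Francesco and Guitter computed
the two-point function \cite{BDG1} and the series of trees with labels in an
interval \cite{BDG2}. Delmas \cite{Del} computed the law of the width of the
Brownian snake, which is the limit law of the radius \cite{CS}. Bousquet-M\'elou
and Chapuy \cite{BC} counted trees with a given number of vertices of each label,
see also \cite{DM}.

In positive genus, Guitter \cite{Gui} obtained the two-point function of the
torus. Chapuy \cite{Cha} proved that the profile and the radius converge in every
genus, and described the limits by a change of measure from the planar case. This
description involves the whole density of the planar profile, and does not
evaluate the law of the radius. The bijection of Chapuy, F\'eray and Fusy
\cite{CFF} gives a reduction to decorated trees at the discrete level. Bouttier
and Guitter \cite[Section 7.2]{BG} suggested that matrix models could lead to
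explicit formulas for distances in higher genus.

Recently, Buc-d'Alch\'e \cite{BdA} found distances inside a matrix model. Using
the tridiagonal matrices of Dumitriu and Edelman \cite{DE}, he wrote the
cumulants of the $\beta$-ensemble as sums over vertex-labelled maps of elementary
symmetric polynomials in the labels. He asked whether distance statistics in any
genus can be extracted in this way. The difficulty is that the labels are the
distances to a vertex only if they have a single local minimum. In his expansion,
one more handle and two more local minima carry the same power of $\beta$.

Our first result isolates the maps with one minimum, for bipartite
quadrangulations. All maps in this article are orientable. Given a rooted
bipartite quadrangulation $\q$, we write $|\q|$ for its number of faces, $g(\q)$
for its genus, and $d_v$ for the distance from the root vertex $v_*$ to a vertex
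$v$. Its \emph{radius} is $\max_v d_v$. Let $k_i(\q)$ be the number of edges that
join a vertex at distance $i-1$ to a vertex at distance $i$. We denote by
$\mathcal Q_r$ the set of these quadrangulations, of all genera, with radius $r$.

Let $J$ be the symmetric tridiagonal matrix of size $r+1$ with zero diagonal and
independent off-diagonal entries $b_1,\dots,b_r$, where $\sqrt2\,b_i$ has the chi
distribution with parameter $2N_i$. Set
\[
Z_r(\bm N;t)=\E\exp\Bigl(\frac t4\Tr J^4\Bigr).
\]
This is a formal series in $t$ whose coefficients are polynomials in
$\bm N=(N_1,\dots,N_r)$.

\begin{theorem}\label{thm:profile}
For every $r\geq2$,
\[
\sum_{\q\in\mathcal Q_r}k_r(\q)\,t^{|\q|}\prod_{v\neq v_*}N_{d_v}
=t^{r-1}N_1\cdots N_r\;Z_r(\bm 1+\bm N;t)\,Z_r(\bm 1-\bm N;-t).
\]
\end{theorem}

By Euler's formula, each monomial on the left determines the genus. The factor
$k_r(\q)$ can be removed, and Corollary \ref{cor:closed} gives a closed formula
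for the number of quadrangulations with a prescribed profile.

To compare with \cite{BdA}, put
$\Xi_r(\beta,N)=Z_r\bigl((\frac\beta2(N-i))_{i\le r};\frac{2t}\beta\bigr)$. This
is the expectation of $\exp(\frac{\beta t}8\Tr T^4)$, where $T$ is the upper left
corner of size $r+1$ of the $N\times N$ Dumitriu--Edelman matrix, with its
diagonal erased. Since $\q$ has $|\q|+2-2g(\q)$ vertices, Theorem
\ref{thm:profile} specializes as follows.

\begin{corol}\label{cor:beta}
For every $r\geq2$,
\[
\sum_{\q\in\mathcal Q_r}k_r(\q)\,t^{|\q|}\Bigl(\frac2\beta\Bigr)^{2g(\q)}
\prod_{v\neq v_*}(N-d_v)
=t^{r-1}\,\Xi_r\Bigl(\beta,N+\frac2\beta\Bigr)\,
\Xi_r\Bigl(-\beta,N-\frac2\beta\Bigr)\prod_{i=1}^r(N-i).
\]
\end{corol}

The powers of $\beta$ now separate the genera, and the powers of $N$ separate the
elementary symmetric polynomials in the distances.

Our second result concerns the scaling limit. Fix $g\geq1$. Take a uniform rooted
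bipartite quadrangulation of genus $g$ with $n$ faces, and a uniform vertex in
it. The largest distance to this vertex, divided by $(8n/9)^{1/4}$, converges in
law to a random variable $R_g$ \cite{Cha,Bet}. It is the radius of the Brownian
surface of genus $g$ \cite{BM}, seen from a uniform point.

Let $V(z)=z^3/3-z$ and $p^2=2(V(z)-w)$. The WKB momentum
$P(z,w)=\sum_{n\geq0}\hbar^{2n}P_n$ (see \cite{Dun}) is defined recursively by
$P_0=p$ and
\begin{equation}\label{eq:wkb}
P^2+\hbar^2P^{1/2}\,\partial_z^2\bigl(P^{-1/2}\bigr)=p^2 .
\end{equation}
For $w>-2/3$, let $z_0>1$ be the largest solution of $V(z_0)=w$. Let $\gamma$ be
the path that comes from $+\infty$ with $p<0$, turns once around $z_0$, and
returns to $+\infty$ with $p>0$. We define the complete elliptic integrals
\[
T_n(w)=-\int_\gamma\partial_wP_n\,\dd z,\qquad\text{so that}\qquad
T_0(w)=2\int_{z_0}^\infty\frac{\dd z}{\sqrt{2(V(z)-w)}} .
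\]
Writing $z=z_0+u$ shows that $T_0'<0$, and $T_0$ maps $(-2/3,\infty)$ onto
$(0,\infty)$. Let $r\mapsto w(r)$ be its inverse. Finally, define functions
$B_{g,j}$ by
\begin{equation}\label{eq:B}
\sum_{g,j\geq0}\hbar^{2g}\xi^jB_{g,j}(w)
=\exp\Bigl(\xi T_0(w)-\sum_{n\geq0}\hbar^{2n}\int_{-\xi/2}^{\xi/2}
T_n(w+\hbar u)\,\dd u\Bigr).
\end{equation}
Each $B_{g,j}$ is a polynomial in the $T_n$ and their derivatives.

\begin{theorem}\label{thm:radius}
Let $g\geq1$, and let $\mathcal A$ be a Gamma variable with shape $(5g-3)/2$ and
scale $1$, independent of $R_g$. Then $(8\mathcal A)^{1/4}R_g$ has a density on
$(0,\infty)$, which is proportional to
\[
\rho_g(r)=\sum_{j=1}^{3g}\frac{\dd^j}{\dd r^j}
\Bigl(B_{g,j}(w(r))\,|w'(r)|\Bigr).
\]
\end{theorem}

This determines the law of $R_g$, because the characteristic function of
$\log\mathcal A$ does not vanish. For the torus, the result reads as follows.

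\begin{corol}\label{cor:torus}
For every $r>0$,
\[
\E\exp\Bigl(-\frac{r^4}{8R_1^4}\Bigr)
=-5-36\Bigl(\frac{w}{w'}\Bigr)'(r)-12\Bigl(\frac1{w'}\Bigr)'''(r).
\]
In particular, with $\mathrm B$ the Beta function,
$\E R_1^{-4}=4860\,\bigl(\frac{4\pi}{\sqrt3}-7\bigr)\,
\mathrm B\bigl(\frac16,\frac12\bigr)^{-6}$.
\end{corol}

Both theorems are proved by replacing each $b_i^2$ with a matrix of size $m$, so
that $m$ counts the local minima. The resulting chain of matrices satisfies the
Toda equation in $m$, from which we extract the term of order one at $m=0$. The
Toda equation for matrix chains is classical \cite{GMMMO}. The idea that it
factorizes at $m=0$ into the models of sizes $1$ and $-1$ is due to Splittorff
and Verbaarschot \cite{SV}, who used it for spectral correlations. The method
needs complex matrices and interactions between neighbours only. Thus we answer
the question of \cite{BdA} for quadrangulations, but not for general face
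degrees, and we say nothing about non-orientable surfaces.

In Section \ref{sec:chain}, we recall the Toda equation. In Section
\ref{sec:profile}, we prove Theorem \ref{thm:profile}. In Section
\ref{sec:brownian}, we express the law of $R_g$ as a sum over cubic maps. We
evaluate this sum in Section \ref{sec:radius}, which proves Theorem
\ref{thm:radius}. Corollary \ref{cor:torus} is derived in Appendix
\ref{sec:torus}.

\section{Chains of matrices}\label{sec:chain}

Let $\mathcal H_m$ be the space of Hermitian matrices of size $m$. Fix $r\geq1$,
nonzero real numbers $t_1,\dots,t_{r-1}$, and functions
$\omega_1,\dots,\omega_r$ on $\R$. Set $I_0=1$ and
\[
I_m(u,v)=\int_{\mathcal H_m^r}
\exp\Bigl(u\Tr M_1+v\Tr M_r+\sum_{i<r}t_i\Tr M_iM_{i+1}\Bigr)
\prod_{i=1}^r\det\omega_i(M_i)\,\dd M_i .
\]
We assume that these integrals converge absolutely for $(u,v)$ in an open set.

\begin{lemma}\label{lem:toda}
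For $m\geq1$, there is a constant $c$, depending only on $m$ and $r$, such that
\[
I_m\,\partial_u\partial_vI_m-\partial_uI_m\,\partial_vI_m
=c\,t_1\cdots t_{r-1}\,I_{m+1}I_{m-1}.
\]
The same holds order by order if the $\omega_i$ are formal series in a parameter.
\end{lemma}

\begin{proof}
Diagonalize each $M_i$, with eigenvalues $\bm\lambda^i$, and integrate over the
eigenvectors with the Harish-Chandra--Itzykson--Zuber formula \cite{IZ}. The
Vandermonde determinants $\Delta$ cancel, except at the two ends. Up to a
constant depending on $m$ and $r$, the quantity $I_m\prod_it_i^{\binom m2}$
equals
\[
\int\Delta(\bm\lambda^1)\Delta(\bm\lambda^r)
\prod_{i<r}\det\bigl(\ee^{t_i\lambda^i_a\lambda^{i+1}_b}\bigr)_{a,b}
\prod_a\ee^{u\lambda^1_a+v\lambda^r_a}
\prod_{i,a}\omega_i(\lambda^i_a)\,\dd\lambda^i_a .
\]
By Andr\'eief's identity, applied $r$ times, this is $m!^rD_m$ with
$D_m=\det(\partial_u^a\partial_v^bI_1)_{0\leq a,b<m}$. The Desnanot--Jacobi
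identity gives
$D_m\partial_u\partial_vD_m-\partial_uD_m\partial_vD_m=D_{m+1}D_{m-1}$. We
conclude using $\binom{m+1}2+\binom{m-1}2-2\binom m2=1$. Every step remains
valid for formal series.
\end{proof}

\section{The distance profile of quadrangulations}\label{sec:profile}

\subsection{Labelled one-face maps}

\begin{definition}
Let $\q\in\mathcal Q_r$. We denote by $n_i(\q)$ the number of vertices at
distance $i$ from $v_*$. We denote by $c_i(\q)$ the number of faces whose corners
are at distances $(i-1,i,i-1,i)$, for $1\leq i\leq r$. We denote by $f_i(\q)$ the
number of faces whose corners are at distances $(i-1,i,i+1,i)$, for $1\leq i<r$.
\end{definition}

We use the bijection of Marcus and Schaeffer in the following form.

\begin{theorem}[\cite{CMS}]\label{thm:cms}
Rooted bipartite quadrangulations of genus $g$ are in bijection with rooted
one-face maps of genus $g$ whose vertices carry positive integer labels, such
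that the root has label $1$ and adjacent labels differ by at most $1$. The map
associated with $\q$ has $n_i(\q)$ vertices and $k_i(\q)$ corners of label $i$,
$c_i(\q)$ edges with labels $(i,i)$, and $f_i(\q)$ edges with labels $(i,i+1)$.
\end{theorem}

In particular, $k_i=f_{i-1}+2c_i+f_i$, with the convention $f_0=f_r=0$.

\subsection{Wishart matrices and proof of Theorem \ref{thm:profile}}

Let $M_i=X_iX_i^*$, where $X_1,\dots,X_r$ are independent matrices of sizes
$m\times N_i$ with independent standard complex Gaussian entries. We consider the
formal series in $\bm s,\bm t,u,v$
\[
\cZ_m(\bm N;\bm s,\bm t)=\E\exp\Bigl(\sum_{i\le r}\frac{s_i}2\Tr M_i^2
+\sum_{i<r}t_i\Tr M_iM_{i+1}+u\Tr M_1+v\Tr M_r\Bigr).
\]
We call \emph{leg} a half-edge that is not matched with another one.

\begin{lemma}\label{lem:wick}
The series $\log\cZ_m$ counts connected maps with legs, having at least one
half-edge, whose vertices carry labels in $\{1,\dots,r\}$ that differ by at most
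$1$ along edges. A map has weight $1/|\Aut|$, multiplied by
\begin{itemize}
\item $m$ per face and $N_i$ per vertex of label $i$,
\item $s_i$ per edge $(i,i)$ and $t_i$ per edge $(i,i+1)$,
\item $u$ or $v$ per leg, the $u$-legs being at vertices of label $1$ and the
$v$-legs at vertices of label $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Expand the exponential, and view each factor $M_i$ as a half-edge of label $i$.
The traces define an involution $\alpha$ of the half-edges, whose fixed points
are the legs. Wick's formula reads
\[
\E\prod_h(M_i)_{a_hb_h}=\sum_\sigma N_i^{\#\sigma}\prod_h\delta_{a_h,b_{\sigma(h)}},
\]
where $\sigma$ runs over the permutations of the half-edges of label $i$, and
$\#\sigma$ is its number of cycles. These cycles are the vertices. Summing over
the indices gives a factor $m$ for each face. The logarithm selects the connected
maps.
\end{proof}

The coefficients of $\cZ_m$ are thus polynomials in $m$ and $\bm N$, which
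defines $\cZ_m$ for all values of these parameters. We have $\cZ_0=1$. In a map,
the number of vertices plus the number of faces has the parity of the number of
edges. Hence
\begin{equation}\label{eq:sign}
\cZ_{-1}(\bm N;\bm s,\bm t)=\cZ_1(-\bm N;-\bm s,-\bm t).
\end{equation}

\begin{prop}\label{prop:factor}
For $r\geq2$ and $u=v=0$,
\[
\sum_{\q\in\mathcal Q_r}k_r(\q)\,\bm N^{\bm n(\q)}\bm s^{\bm c(\q)}\bm t^{\bm f(\q)}
=\cZ_1(\bm 1+\bm N;\bm s,\bm t)\,\cZ_1(\bm 1-\bm N;-\bm s,-\bm t)
\prod_{i\le r}N_i\prod_{i<r}t_i .
\]
\end{prop}

\begin{proof}
Let first $N_i\geq m\geq1$ be integers. The density of $M_i$ is proportional to
$\det\omega_i(M_i)$, where
$\omega_i(\lambda)=\lambda^{N_i-m}\ee^{-\lambda}\mathbf 1_{\lambda>0}$. In size
$m\pm1$, the same function $\omega_i$ corresponds to the parameter $N_i\pm1$. For
$s_i,t_i\leq0$ and $u,v<1/2$, the expectation defining $\cZ_m$ is finite. It is
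smooth up to the boundary of this region, and its Taylor series at the origin is
the formal series. Lemma \ref{lem:toda} therefore gives
\begin{equation}\label{eq:todaZ}
\partial_u\partial_v\log\cZ_m(\bm N)
=C\,t_1\cdots t_{r-1}\,
\frac{\cZ_{m+1}(\bm N+\bm 1)\,\cZ_{m-1}(\bm N-\bm 1)}{\cZ_m(\bm N)^2},
\end{equation}
where $C$ depends only on $m$ and $\bm N$.

Set $u=v=0$. Only one connected map contributes to the coefficient of
$t_1\cdots t_{r-1}$ on the left, namely the path with labels $1,\dots,r$ and a
leg at each end. Hence $C=mN_1\cdots N_r$. The coefficients of both sides of
\eqref{eq:todaZ} are now polynomials in $(m,\bm N)$. They agree on a Zariski
dense set, so they are equal.

We extract the coefficient of $m^1$. By \eqref{eq:sign}, the right side gives the
announced product. The left side counts one-face maps with one $u$-leg and one
$v$-leg. The $u$-leg is a root corner of label $1$, and the $v$-leg is the choice
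of a corner of label $r$. Theorem \ref{thm:cms} ends the proof.
\end{proof}

When $m=1$, the variable $M_i$ has the law of $b_i^2$. Moreover,
$\frac14\Tr J^4=\frac12\sum_ib_i^4+\sum_ib_i^2b_{i+1}^2$. Theorem
\ref{thm:profile} is thus the case $s_i=t_i=t$ of Proposition \ref{prop:factor}.

\subsection{A closed formula}

We use the multi-index notation $|\bm c|=\sum_ic_i$ and $\bm c!=\prod_ic_i!$.

\begin{corol}\label{cor:closed}
Let $r\geq2$, $c_1,\dots,c_r\geq0$ and $f_1,\dots,f_{r-1}\geq1$. The number of
$\q\in\mathcal Q_r$ with face counts $\bm c,\bm f$ and with $n_i$ vertices at
distance $i$, for each $i$, is the coefficient of $N_1^{n_1}\cdots N_r^{n_r}$ in
\[
\frac1{2^{|\bm c|}k_r}
\sum_{\substack{\bm c'+\bm c''=\bm c\\ \bm f'+\bm f''=\bm f-\bm 1}}
\frac{(-1)^{|\bm c''|+|\bm f''|}}{\bm c'!\,\bm c''!\,\bm f'!\,\bm f''!}
\prod_{i=1}^r\ \prod_{j=-k_i''}^{k_i'}(N_i+j),
\]
where $k_i'=f'_{i-1}+2c_i'+f_i'$ and $k_i''=f''_{i-1}+2c_i''+f_i''$. Their genus
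is $(|\bm c|+|\bm f|+1-|\bm n|)/2$.
\end{corol}

\begin{proof}
For $m=1$, we have $\E M_i^k=N_i(N_i+1)\cdots(N_i+k-1)$. Insert these moments in
Proposition \ref{prop:factor}, and note that $\sum_ik_i''$ is even.
\end{proof}

\begin{ex}
For $r=2$, $\bm c=0$ and $f_1=3$, the polynomial is
$N_1N_2(N_1^2+3N_1N_2+N_2^2+1)$. It counts five quadrangulations of the sphere
and one of the torus.
\end{ex}

\section{Brownian surfaces and cubic maps}\label{sec:brownian}

\subsection{The continuous labelled map}

We recall the scaling limit of labelled one-face maps. Let $\mathcal S_g$ be the
finite set of unrooted one-face maps of genus $g$ whose vertices all have degree
$3$. They have $4g-2$ vertices and $6g-3$ edges. Let $\mathbb N_\ell$ be the
excursion measure of the Brownian snake started from the label $\ell$. We
normalize it so that the duration $\sigma$ satisfies
$\mathbb N_\ell(1-\ee^{-\lambda\sigma})=\sqrt{\lambda/2}$.

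\begin{constr}
We define a $\sigma$-finite measure $\mathbf M_g$ as follows.
\begin{enumerate}
\item Choose $\s\in\mathcal S_g$ with weight $1/|\Aut\s|$. Give the label $0$ to
one vertex, and labels distributed under the Lebesgue measure to the others.
\item Replace each edge, with end labels $\ell$ and $\ell'$, by a Brownian bridge
from $\ell$ to $\ell'$ whose length $\zeta$ has the measure
$\frac12(2\pi\zeta)^{-1/2}\ee^{-(\ell-\ell')^2/2\zeta}\,\dd\zeta$.
\item On each side of each bridge $(\ell_t)$, graft a Poisson process of labelled
trees with intensity $2\,\dd t\,\mathbb N_{\ell_t}$.
\end{enumerate}
We denote by $A$ the total duration of the trees, and by $R$ the difference
between the largest and the smallest label.
\end{constr}

Bettinelli \cite{Bet} proved that uniform labelled one-face maps of genus $g$
with $n$ edges, with labels divided by $(8n/9)^{1/4}$, converge to
$\mathbf M_g(\,\cdot\mid A=1)$. He codes the trees on one side of an edge by a
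Brownian first-passage bridge, and step 3 is the decomposition of this path into
excursions. In particular, $R_g$ has the law of $R$ under
$\mathbf M_g(\,\cdot\mid A=1)$.

Multiplying the labels by $a$ multiplies $A$ by $a^4$ and the measure by
$a^{(4g-3)+(6g-3)}$. Thus $\mathbf M_g(A\leq x)$ is proportional to
$x^{(5g-3)/2}$. Under the finite measure $\ee^{-A/8}\mathbf M_g$, once
normalized, $R$ therefore has the law of $(8\mathcal A)^{1/4}R_g$. We set
\[
F_g(L)=\mathbf M_g\bigl(\ee^{-A/8}(L-R)_+\bigr).
\]
This function is convex and Lipschitz. Since $R>0$ almost everywhere, Theorem
\ref{thm:radius} will follow from
\begin{equation}\label{eq:goal}
F_g''=\rho_g\quad\text{as distributions on }(0,\infty).
\end{equation}

\subsection{Expression in terms of Green functions}

For a cubic map $\s$ and a symmetric kernel $G$ on an interval, we write
\[
\langle\s,G\rangle=\frac1{|\Aut\s|}\int
\prod_{\text{edges }vv'}G(s_v,s_{v'})\prod_{\text{vertices }v}\dd s_v .
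\]
It is classical (see \cite{Del}) that the function
\[
\varphi_L(s)=4\,\mathbb N_s\bigl(1-\ee^{-\sigma/8}\,
\mathbf 1\{\text{all labels are in }(0,L)\}\bigr)
\]
solves $\varphi''=\varphi^2-1=V'(\varphi)$ on $(0,L)$. It is larger than $1$ and
tends to infinity at both ends. For such a solution, the constant
$w=V(\varphi)-\varphi'^2/2$ satisfies $T_0(w)=L$, so the solution is unique. Let
$G_L$ be the Green function of $-\partial^2+2\varphi_L$ that vanishes at both
ends of $(0,L)$.

\begin{lemma}\label{lem:schemes}
We have $F_g(L)=\sum_{\s\in\mathcal S_g}\langle\s,G_L\rangle$.
\end{lemma}

\begin{proof}
The quantity $(L-R)_+$ is the measure of the set of translations that bring all
labels into $(0,L)$. Hence $F_g(L)$ is the integral of $\ee^{-A/8}$ over the
configurations with labels in $(0,L)$, when no vertex label is fixed. By the
exponential formula, the trees on the two sides of a bridge contribute
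$\exp(-\int\varphi_L(\ell_t)\,\dd t)$. By the Feynman--Kac formula, the integral
over the bridge is the kernel of
$\frac12(-\frac12\partial^2+\varphi_L)^{-1}$, which is $G_L$.
\end{proof}

The next lemma allows us to stay away from the poles of $\varphi_L$.

\begin{lemma}\label{lem:cutoff}
Let $0<\delta,\delta'\leq\eta<L/4$, and let $G$ be the Green function of
$-\partial^2+2\varphi_L$ on $[\delta,L-\delta']$ with Dirichlet conditions. Then
\[
F_g(L)=\sum_{\s\in\mathcal S_g}\langle\s,G\rangle+O(\eta^3),
\]
uniformly for $L$ in a compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
Near $0$ we have $2\varphi_L(s)=12s^{-2}+O(s^2)$, and symmetrically near $L$. The
equation $\psi''=2\varphi_L\psi$ thus has regular singular points at $0$ and $L$,
with exponents $4$ and $-3$. For $s\leq s'$, the value $G_L(s,s')$ is
proportional to $\psi_-(s)\psi_+(s')$, where the solutions $\psi_-$ and $\psi_+$
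vanish at $0$ and at $L$ respectively. Denoting by $d,d'$ the distances from
$s,s'$ to $\{0,L\}$, we obtain
\begin{equation}\label{eq:green}
G_L(s,s')\leq C\,\frac{\min(d,d')^4}{\max(d,d')^3}\leq C\min(d,d').
\end{equation}
Extend $G$ by zero. We claim that for all $s,s'$,
\begin{equation}\label{eq:diff}
0\leq G_L(s,s')-G(s,s')\leq C'\eta\,\min(1,\eta/d')^3 .
\end{equation}
If $s$ or $s'$ lies outside $[\delta,L-\delta']$, this follows from
\eqref{eq:green}. Otherwise, the difference solves the homogeneous equation in
$s$. By the maximum principle it lies between $0$ and
$G_L(\delta,s')+G_L(L-\delta',s')$, and \eqref{eq:green} applies again.

Now replace $G_L$ by $G$ in $\langle\s,G_L\rangle$, one edge at a time. Let $v$
be an end of the edge being replaced, and let $d$ be the distance from $s_v$ to
$\{0,L\}$. We bound the change on this edge by \eqref{eq:diff}. As $v$ has degree
$3$, it is incident to another edge, whose factor is at most $Cd$. The remaining
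factors are bounded. The error is thus at most a constant times
$\int_0^L\eta\min(1,\eta/s)^3s\,\dd s=O(\eta^3)$.
\end{proof}

\section{The law of the radius}\label{sec:radius}

We now compute the sum appearing in Lemma \ref{lem:cutoff}. In Section
\ref{sec:cont}, we show that its mixed derivative in the two boundary values
factorizes, as in Theorem \ref{thm:profile}. Each factor is a scalar heat kernel,
and we compute their product in Section \ref{sec:product}. In Section
\ref{sec:limit}, we send the boundary values to infinity.

\subsection{The continuous factorization}\label{sec:cont}

Let $x,y>1$, $r>0$ and $\kappa\in[0,1]$. As $V'$ vanishes at $1$ and increases on
$[1,\infty)$, there is a unique function $\varphi\colon[0,r]\to(1,\infty)$ with
\[
\varphi''=\kappa V'(\varphi),\qquad\varphi(0)=x,\qquad\varphi(r)=y .
\]
We call it the \emph{trajectory}. Let $G$ be the Dirichlet Green function of
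$-\partial^2+2\kappa\varphi$ on $[0,r]$. We set
\[
S=\int_0^r\Bigl(\frac{\varphi'^2}2+\kappa V(\varphi)\Bigr)\dd s,\qquad
\Phi_g=\kappa^{4g-2}\sum_{\s\in\mathcal S_g}\langle\s,G\rangle .
\]
The operator $-\partial^2+2\kappa\varphi$ is invertible. By the implicit function
theorem, all these quantities are analytic in $(x,y,r,\kappa)$, including at
$\kappa=0$.

Let $X$ be a Brownian bridge in $\mathcal H_m$, of duration $r$, from
$x\,\mathrm{Id}$ to $y\,\mathrm{Id}$, whose entries have variance $\hbar$ per
unit time. This is the matrix quantum mechanics of \cite{BIPZ}. We define the
formal series in $\kappa$
\[
K_m(\hbar)=\ee^{-m(x-y)^2/2\hbar r}\;
\E\exp\Bigl(-\frac\kappa\hbar\int_0^r\Tr V(X_s)\,\dd s\Bigr).
\]
Substitute $X=\varphi\,\mathrm{Id}+\sqrt\hbar\,Y$. The action, including its
kinetic part, becomes
\[
\frac{mS}\hbar+\frac12\int_0^r\Tr\bigl(Y'^2+2\kappa\varphi Y^2\bigr)\dd s
+\frac{\kappa\sqrt\hbar}3\int_0^r\Tr Y^3\,\dd s .
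\]
The Cameron--Martin and Wick formulas, used order by order in $\kappa$, give the
usual expansion
\begin{equation}\label{eq:loop}
\log K_m=-\frac{mS}\hbar-\frac{m^2}2\log D
+\sum_{\s}m^{\mathrm f(\s)}(\kappa^2\hbar)^{\mathrm v(\s)/2}\langle\s,G\rangle .
\end{equation}
The sum runs over connected cubic maps, with $\mathrm f(\s)$ faces and
$\mathrm v(\s)$ vertices, and $D>0$ is the Fredholm determinant of
$1+2\kappa\varphi(-\partial^2)^{-1}$. This defines $K_m$ for all $m$. By Euler's
formula, $\mathrm f(\s)$ and $\mathrm v(\s)/2$ have the same parity, so that
$K_{-1}(\hbar)=K_1(-\hbar)$. We write
\[
r^{-1/2}K_1(\hbar)=\ee^{-S/\hbar}\,a(\hbar).
\]
By \eqref{eq:loop}, $a(\hbar)$ is a formal power series in $\hbar$ whose
coefficients are real analytic functions of $(x,y,r,\kappa)$.

\begin{prop}\label{prop:cont}
For all $x,y>1$, $r>0$ and $\kappa\in[0,1]$,
\[
-\partial_x\partial_yS+\sum_{g\geq1}\hbar^{2g}\,\partial_x\partial_y\Phi_g
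=a(\hbar)\,a(-\hbar).
\]
\end{prop}

\begin{proof}
In the definition of $K_m$, replace the integral by the Riemann sum over the
times $\theta,2\theta,\dots,n\theta$, where $\theta=r/(n+1)$. Up to a factor
independent of $x,y,\kappa$, the result is
\[
\ee^{-m(x^2+y^2)/2\hbar\theta}\,
I_m\Bigl(\frac x{\hbar\theta},\frac y{\hbar\theta}\Bigr),
\]
for the chain of length $n$ with $t_i=1/\hbar\theta$ and
$\omega_i(z)=\exp(-z^2/\hbar\theta-\kappa\theta V(z)/\hbar)$. Lemma
\ref{lem:toda} shows that the discretized series satisfy
\[
\partial_x\partial_y\log K_m=\frac m{\hbar r}\,\frac{K_{m+1}K_{m-1}}{K_m^2},
\]
where the constant is identified by setting $\kappa=0$. At each order in
$\kappa$, both sides are polynomials in $x,y,m$ of degree bounded independently
of $n$, whose coefficients converge as $n\to\infty$. The identity thus holds for
$K_m$ itself, and for all $m$.

We extract the coefficient of $m^1$. By \eqref{eq:loop}, the left side gives
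$\partial_x\partial_y(-S/\hbar+\sum_g\hbar^{2g-1}\Phi_g)$. The right side gives
$K_1(\hbar)K_1(-\hbar)/\hbar r=a(\hbar)a(-\hbar)/\hbar$. This proves the claim
for Taylor series at $\kappa=0$. Analyticity extends it to $\kappa\in[0,1]$.
\end{proof}

\subsection{The product of the two heat kernels}\label{sec:product}

Let $\kappa=1$, and assume that $\varphi'(0)\neq0$ and $\varphi'(r)>0$. The
trajectory is strictly convex, so it either increases or turns back once. Let
$w=w(x,y,r)$ be the constant $V(\varphi)-\varphi'^2/2$. We set
\[
\tau(w)=\sum_{n\geq0}\hbar^{2n}\tau_n(w)=-\int_x^y\partial_wP(z,w)\,\dd z .
\]
The path follows the trajectory, with $p=\varphi'$, and goes around the turning
point if there is one. For fixed $x$ and $y$, the $\tau_n$ are analytic near
$w(x,y,r)$, and $\tau_0(w(x,y,r))=r$. With $w_\pm=w\pm\hbar\xi/2$, we define
series $C_j$ in $\hbar^2$ by
\begin{equation}\label{eq:C}
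\sum_{j\geq0}C_j(w)\,\xi^j=
\frac{\exp\bigl(\xi\tau_0(w)-\int_{-\xi/2}^{\xi/2}\tau(w+\hbar u)\,\dd u\bigr)}
{\sqrt{P(x,w_+)P(x,w_-)}\,\sqrt{P(y,w_+)P(y,w_-)}} .
\end{equation}
The square roots are chosen with leading terms $\varphi'(0)$ and $\varphi'(r)$.
At each order in $\hbar$, only finitely many $C_j$ are nonzero.

\begin{prop}\label{prop:wkb}
If $\kappa=1$, $\varphi'(0)\neq0$ and $\varphi'(r)>0$, then
\begin{equation}\label{eq:product}
a(\hbar)\,a(-\hbar)=\sum_{j\geq0}\partial_r^j\bigl(C_j(w)\,\partial_rw\bigr),
\end{equation}
where the derivatives are taken at fixed $x$ and $y$.
\end{prop}

\begin{proof}
We first take $x<y$ and $\kappa$ small, with $V$ replaced by $\kappa V$ in the
definitions of $p$, $P$ and $w$.

\emph{Step 1: the heat kernel.} The series $(2\pi\hbar r)^{-1/2}K_1$ is the
perturbation series of the kernel of $\ee^{-rH/\hbar}$, where
$H=-\frac{\hbar^2}2\partial_z^2+\kappa V$. Let $\operatorname{Re}w<0$. As $V$ is
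a polynomial, \eqref{eq:wkb} shows that each coefficient of $P$ in $\kappa$ is a
polynomial in $z$, $\hbar^2$ and $(-2w)^{\pm1/2}$. Thus
\[
\psi_\pm(z)=P^{-1/2}\exp\Bigl(\pm\frac1\hbar\int_0^zP\Bigr)
\]
are exact solutions of $H\psi=w\psi$, order by order in $\kappa$. They decay at
$\mp\infty$, and their Wronskian is $2/\hbar$. The kernel of $\hbar(H-w)^{-1}$ is
therefore $\psi_+(x)\psi_-(y)$. Laplace inversion gives, order by order in
$\kappa$,
\[
\frac{K_1(\hbar)}{\sqrt{2\pi\hbar r}}=\frac1{2\pi\ii\hbar}\int_{w_0+\ii\R}
\frac{\exp\bigl(-\frac1\hbar\bigl(rw+\int_x^yP\,\dd z\bigr)\bigr)}
{\sqrt{P(x,w)P(y,w)}}\,\dd w,\qquad w_0=-\frac{(y-x)^2}{2r^2}.
\]
At $\kappa=0$, the phase is $rw+(y-x)\sqrt{-2w}$. It has a nondegenerate critical
point at $w_0$, where its real part attains its strict minimum on the contour.
Laplace's method applies to each coefficient in $\kappa$, and a saddle point
expansion commutes with Taylor expansion in a parameter. Hence, for small
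$\kappa$, the series $(2\pi\hbar)^{-1/2}\ee^{-S/\hbar}a(\hbar)$ is the formal
saddle point expansion of the right side at the solution of $\tau_0(w)=r$.

\emph{Step 2: the product.} The coefficients of a saddle point expansion are
given by universal formulas, so we may compute them with $\hbar=\ii h$, $h>0$.
Truncate $P$ at a high order in $\hbar$. It is then real for real $w$ near $w_0$,
because it is even in $\hbar$. Let $\chi$ be a smooth cutoff equal to $1$ near
$w_0$, and let
\[
W(r,h)=\frac1{\sqrt{2\pi h}}\int_\R\chi(w)\,
\frac{\exp\bigl(\frac\ii h\bigl(rw+\int_x^yP\,\dd z\bigr)\bigr)}
{\sqrt{P(x,w)P(y,w)}}\,\dd w .
\]
By Step 1 and stationary phase, $|W|^2$ has the asymptotic expansion
$a(\ii h)a(-\ii h)$ up to the order of truncation, locally uniformly in $r$.

On the other hand, write $|W|^2$ as a double integral, in the variables
$w\pm h\eta/2$. The measure is $\dd w\,\dd\eta/2\pi$. By \eqref{eq:C} with
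$\xi=\ii\eta$, the Taylor expansion in $h$ of the integrand, for $w$ near $w_0$,
is
\[
\ee^{\ii\eta(r-\tau_0(w))}\sum_jC_j(w)(\ii\eta)^j .
\]
Integrate against a smooth test function of $r$ with small support. This produces
a factor that decays rapidly in $\eta$, whereas the Taylor remainders grow
polynomially. We may thus integrate term by term, and we find
\[
\sum_j\partial_r^j\int C_j(w)\,\delta\bigl(r-\tau_0(w)\bigr)\dd w .
\]
Since $\tau_0'=\int_x^yp^{-3}\dd z>0$, this is the right side of
\eqref{eq:product}.

\emph{Step 3: analytic continuation.} Both sides of \eqref{eq:product} have
analytic coefficients as long as $\varphi'>0$ on $[0,r]$. Suppose that $x$ and
$y$ are bounded, that $(y-x)/r$ is bounded below by a positive constant, and that
$r$ is small. Then $\varphi'>0$ for all $\kappa\in[0,1]$, so \eqref{eq:product}
holds at $\kappa=1$.

Now let $\kappa=1$. Any trajectory with $\varphi'(r)>0$ can be deformed into one
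of these short trajectories, by moving its starting point towards its end. It
remains to check that the coefficients of the right side of \eqref{eq:product}
are meromorphic across the hypersurface $\varphi'(0)=0$.

The coefficients of $C_j$ are polynomials in $x$, $y$, $1/\varphi'(0)$,
$1/\varphi'(r)$ and the integrals $\int_x^y\partial_w^lP_n\,\dd z$, $l\geq1$.
Each $\partial_w^lP_n$ is a polynomial in $z$ and $1/p$ that is odd in $p$.
Substitute $z=\varphi(s)$ and $p=\varphi'(s)$. The integral becomes an integral
from $0$ to $r$ in the complex variable $s$. The only pole of the integrand near
$[0,r]$ is the simple zero $s_0$ of $\varphi'$. The function $\varphi$ is even
about $s_0$, hence so is the integrand, and the residue vanishes. The integral is
therefore a single-valued meromorphic function of $(x,y,r)$ as $s_0$ moves around
$0$. This proves \eqref{eq:product} on both sides of the hypersurface.
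\end{proof}

\subsection{Proof of Theorem \ref{thm:radius}}\label{sec:limit}

Let $\kappa=1$, let $r$ vary in a compact subset of $(0,\infty)$, and let
$x,y\to\infty$. We take the path that goes around the turning point. Since
$\partial_wP_n=O(z^{-3/2})$, we have $\tau_n\to T_n$, uniformly for $w$ in a
complex neighbourhood of the values $w(r)$. As $T_0'\neq0$, the equation
$\tau_0(w)=r$ has a solution that converges to $w(r)$, with all its derivatives
in $r$. By uniqueness of the trajectory, this solution is $w(x,y,r)$, and
$\varphi'(0)<0<\varphi'(r)$.

The denominator of \eqref{eq:C}, divided by $-2\sqrt{V(x)V(y)}$, tends to $1$
coefficientwise. The numerator tends to \eqref{eq:B}. Since $-w'=|w'|$,
Propositions \ref{prop:cont} and \ref{prop:wkb} give, uniformly in $r$,
\begin{equation}\label{eq:limit}
2\sqrt{V(x)V(y)}\;\partial_x\partial_y\Phi_g\longrightarrow\rho_g(r).
\end{equation}

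We change variables to
\[
\varepsilon=\int_x^\infty\frac{\dd z}{\sqrt{2V(z)}},\qquad
\varepsilon'=\int_y^\infty\frac{\dd z}{\sqrt{2V(z)}} .
\]
Then \eqref{eq:limit} says that
$\partial_\varepsilon\partial_{\varepsilon'}\Phi_g\to\rho_g(r)$ as
$\varepsilon,\varepsilon'\to0$. The trajectory extends to a solution that blows
up at both ends of an interval $(-\delta,r+\delta')$. As $w$ stays bounded,
$\delta=\varepsilon+O(\varepsilon^7)$ and
$\delta'=\varepsilon'+O(\varepsilon'^7)$. This extension is a translate of
$\varphi_L$, with $L=r+\delta+\delta'$. By Lemma \ref{lem:cutoff}, and since
$F_g$ is Lipschitz,
\[
\Phi_g=F_g(r+\varepsilon+\varepsilon')
+O\bigl(\max(\varepsilon,\varepsilon')^3\bigr).
\]
Integrating $\partial_\varepsilon\partial_{\varepsilon'}\Phi_g$ over $(0,h)^2$,
we get
\[
F_g(r+2h)-2F_g(r+h)+F_g(r)=h^2\rho_g(r)+o(h^2),
\]
locally uniformly in $r$. This implies \eqref{eq:goal}, and proves Theorem
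\ref{thm:radius}.\qed

\appendix
\section{The radius of the Brownian torus}\label{sec:torus}

We prove Corollary \ref{cor:torus}. By \eqref{eq:B}, we have $B_{1,1}=-T_1$,
$B_{1,2}=0$ and $B_{1,3}=-T_0''/24$. By \eqref{eq:wkb}, we have
$P_1=-\frac12p^{-1/2}\partial_z^2p^{-1/2}$. Integrating by parts,
\[
\int_\gamma P_1\,\dd z=\frac18\int_\gamma\frac{V'^2}{p^5}\,\dd z
=\frac1{12}\int_\gamma\frac{z}{p^3}\,\dd z=-\frac{T_0}{48}-\frac{wT_0'}8 .
\]
The last equality follows from
$\partial_z(z/p)=-\frac12p^{-1}-(3w+2z)p^{-3}$ and
$T_0'=\int_\gamma p^{-3}\dd z$. As $T_0(w(r))=r$ and $T_0'(w(r))=1/w'(r)$, we
obtain
\[
\rho_1=U'',\qquad
U(r)=\frac r{48}+\frac{w}{8w'}+\frac1{24}\Bigl(\frac1{w'}\Bigr)''.
\]

For large $w$, the substitution $z=(3w)^{1/3}u$ gives a convergent expansion in
powers of $w^{-2/3}$,
\[
T_0(w)=w^{-1/6}\bigl(c+c'w^{-2/3}+\cdots\bigr),\qquad
c=\frac{\sqrt2}{3^{2/3}}\,\mathrm B\Bigl(\frac16,\frac12\Bigr),\quad
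c'=\frac{\mathrm B(\frac56,-\frac12)}{3^{1/3}\sqrt2}=-\frac{2\pi}{\sqrt3\,c}.
\]
Hence $r^6w(r)$ is an analytic function of $r^4$ near $0$, and
\[
U(r)=\Bigl(\frac{\pi}{6\sqrt3}-\frac7{24}\Bigr)\frac{r^5}{c^6}+O(r^9).
\]
In particular $U'(0)=0$, so that $\mathbf M_1(\ee^{-A/8};R\leq r)=U'(r)$.

The total mass is computed as in Lemma \ref{lem:schemes}, with the constant $1$
in place of $\varphi_L$. The set $\mathcal S_1$ contains one map, which has two
vertices, three edges and six automorphisms. Thus
\[
\mathbf M_1(\ee^{-A/8})
=\frac16\int_\R\Bigl(\frac{\ee^{-\sqrt2|s|}}{2\sqrt2}\Bigr)^3\dd s=\frac1{288}.
\]
For $g=1$, the variable $\mathcal A$ is exponential. Therefore
$1-\E\exp(-r^4/8R_1^4)=288\,U'(r)$, which is the first formula of Corollary
\ref{cor:torus}. The second follows by dividing by $r^4/8$ and letting $r\to0$,
by monotone convergence.

\end{document}
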